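\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Sn}{\mathbb{S}^{n-1}}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}
\title{A Proof of the Double Cap Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a measurable subset of $\Sn$ with no two orthogonal points has at most the measure of two opposite caps of radius $\pi/4$. This solves Witsenhausen's problem in every dimension, as conjectured by Kalai. For $n\geq3$ we also prove uniqueness and sharp stability. The proof maximizes over compact approximating classes and sums the second variation over a deformation by the general linear group.
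\end{abstract}
\maketitle

\section{Introduction}

In a note of 1974, Witsenhausen \cite{W} asked how large a measurable subset of the sphere can be if no two of its points are orthogonal. Let
\[
\Sn=\left\{x\in\mathbb{R}^{n}:|x|=1\right\},\qquad n\geq2,
\]
with geodesic distance $d$ and uniform probability measure $\sigma$. We write $B(x,r)$ and $\overline{B}(x,r)$ for the open and closed caps of center $x$ and radius $r$. For $0<\rho\leq\pi/4$ and $p\in\Sn$, the double cap $D_{p}=B(p,\rho)\cup B(-p,\rho)$ has measure
\[
\alpha_{n}(\rho)=\frac{\int_{0}^{\rho}\sin^{n-2}t\,dt}{\int_{0}^{\pi/2}\sin^{n-2}t\,dt}.
\]
Put $\alpha_{n}=\alpha_{n}(\pi/4)$. Then $\alpha_{3}=1-1/\sqrt{2}=0.2928\ldots$ and $\alpha_{n}\sim\sqrt{8/(\pi n)}\,2^{-n/2}$. A double cap of radius $\pi/4$ contains no orthogonal pair, and Kalai's double cap conjecture \cite{K1,K2} asserts that it is the largest such set. We prove the conjecture.

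\begin{theorem}
\label{main}If $A\subset\Sn$ is measurable and contains no two orthogonal points, then
\[
\sigma(A)\leq\alpha_{n}.
\]
For $n\geq3$, equality holds if and only if $A$ differs from a double cap of radius $\pi/4$ by a null set.
\end{theorem}

This inequality is the endpoint of a family. The other members say that in real projective space a ball has the largest volume among all sets of a given diameter less than $\pi/2$.

\begin{theorem}
\label{general}Let $0<\rho\leq\pi/4$. If $A\subset\Sn$ is measurable and
\begin{equ�ation}
\left\vert\ip{x}{y}\right\vert>\cos2\rho\quad\text{for all }x,y\in A,\label{adm}
\end{equation}
then $\sigma(A)\leq\alpha_{n}(\rho)$.
\end{theorem}

The equality statement in Theorem \ref{main} comes from the following estimate, in which the exponent $2$ is optimal.

\begin{theorem}
\label{stab}Let $n\geq3$ and $\rho=\pi/4$. There is $c=c(n)>0$ such that every measurable $A\subset\Sn$ with no two orthogonal points satisfies
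\[
\alpha_{n}-\sigma(A)\geq c\min_{p\in\Sn}\sigma\left(A\triangle D_{p}\right)^{2}.
\]
\end{theorem}

Witsenhausen obtained the bound $1/n$, which is sharp for $n=2$. Frankl and Wilson \cite{FW} proved exponential decay by an algebraic method, and Raigorodskii \cite{Ra} improved the rate. These bounds have the form $(c+o(1))^{-n}$ with $c<1.23$, while the conjectured base is $\sqrt{2}$. DeCorte and Pikhurko \cite{DP} proved that a maximizer exists and obtained the bound $0.313$ for $n=3$. Linear and semidefinite programming \cite{DOV,BKOV} later brought this below $0.298$ and improved the bounds in other low dimensions. Mudgal \cite{Mu} showed that on $\mathbb{S}^{2}$ it suffices to consider finite unions of convex sets. To our knowledge the conjecture was open for every $n\geq3$.

Our scheme is taken from Hang and Wang's proof \cite{HW} of the Frank--Lieb inequality \cite{FL}. They avoid the extremals of the critical problem and work with compact, subcritical problems. A noncompact group of automorphisms shows that certain variations of a subcritical extremal are automatically admissible. The second variations are then added up, as in \cite{FL}, and the sharp inequality follows in the limit. (Summing second variations over such a family of fields is also familiar from Lawson and Simons \cite{LS}.)

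Here the compact problems are obtained by limiting the number of pieces of $A$, and the main task is to find the group. Linear maps do not preserve orthogonality. However, $\ip{x}{y}<0$ means that the closed caps of radius $\pi/4$ about $x$ and $y$ are disjoint, and every bijection preserves disjointness. So we thicken each piece by $\pi/4$, apply $x\mapsto gx/|gx|$ with $g\in GL^{+}(n,\mathbb{R})$, and shrink by $\pi/4$. The result again has no orthogonal pair. The second variation of its measure, summed over all directions in the group, is nonnegative. By the strong maximum principle a maximizer remains a maximizer for all $g$. Letting $g$ degenerate then pushes it into a double cap.

Section 2 introduces the deformation and illustrates it on sets with a single piece. Section 3 sets up the approximating classes, and Section 4 proves Theorem \ref{general}. Theorem \ref{stab} is proved in Section 5. The last section contains two applications and some open questions.

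\section{Proof of the spherical isodiametric inequality}

From now on we fix $0<\rho\leq\pi/4$ and put $r=\pi/2-\rho$. When all inner products are positive, Theorem \ref{general} reduces to the classical inequality of Schmidt \cite{S},
\begin{equation}
\sigma(K)\leq\tfrac12\alpha_{n}(\rho)\quad\text{if }\operatorname{diam}K\leq2\rho.\label{iso}
\end{equation}
We treat this case first because it already uses the two analytic tools of the general proof.

The connected group $G=GL^{+}(n,\mathbb{R})$ acts on $\Sn$ by the odd homeomorphisms $\Phi_{g}(x)=gx/|gx|$. For an open set $U\subsetneq\Sn$ define
\[
U[g]=\left\{x:\overline{B}(x,r)\subset\Phi_{g}(U)\right\}=\left\{x:d\left(x,\Phi_{g}(\Sn\setminus U)\right)>r\right\}.
\]
This set is open, and $U[kg]=kU[g]$ for $k\in SO(n)$.

For a matrix $X$ and a function $f$ on $G$, let $\partial_{X}f(g)=\frac{d}{dt}|_{t=0}f(e^{tX}g)$. Choose Hilbert--Schmidt orthonormal bases $\{X_{\mu}\}$ of the symmetric matrices and $\{Y_{\nu}\}$ of the skew-symmetric matrices. A function on $G$ that is invariant under left multiplication by $SO(n)$ is a function on the Riemannian symmetric space $SO(n)\backslash G$. The curves $e^{tX}g$ with $X$ symmetric project to geodesics, so the Laplace--Beltrami operator is
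\[
\Delta=\sum_{\mu}\partial_{X_{\mu}}^{2}.
\]
We call a continuous function $u$ subharmonic if $\Delta u\geq0$ in the sense of distributions. By the strong maximum principle, such a function is constant near any local maximum.

\begin{proposition}
\label{sub}The map $g\mapsto\one_{U[g]}$ is continuous from $G$ to $L^{1}(\sigma)$, and the function $g\mapsto\sigma(U[g])$ is subharmonic on $SO(n)\backslash G$.
\end{proposition}

\begin{proof}
Let $\Omega=\Sn\setminus U$. The distance to a nonempty closed set has gradient of length one almost everywhere off that set, so its positive level sets are null. Since $d(x,\Phi_{g}(\Omega))$ is continuous in $(x,g)$, dominated convergence gives the first assertion.

Let $\omega_{1},\omega_{2},\ldots$ be a dense sequence in $\Omega$. The functions
\[
F_{m}(g)=\sigma\left\{x:\Phi_{g}(\omega_{i})\notin B(x,r)\text{ for }1\leq i\leq m\right\}
\]
decrease to $\sigma\{x:d(x,\Phi_{g}(\Omega))\geq r\}=\sigma(U[g])$. It is therefore enough to prove $\Delta F_{m}\geq0$.

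Write $\partial_{ab}$ for the derivative associated with the elementary matrix $e_{a}e_{b}^{T}$. We use the Casimir operator and its symmetric bilinear form,
\[
\square=\sum_{a,b}\partial_{ab}\partial_{ba}=\sum_{\mu}\partial_{X_{\mu}}^{2}-\sum_{\nu}\partial_{Y_{\nu}}^{2},\qquad\Gamma(f_{1},f_{2})=\sum_{a,b}\partial_{ab}f_{1}\,\partial_{ba}f_{2}.
\]
Conjugation by $SO(n)$ takes each of our two bases to an orthonormal basis of the same space. Hence $\square$ commutes with left translation by $SO(n)$. It equals $\Delta$ on invariant functions.

Let $J=e_{1}e_{1}^{T}-(\cos^{2}r)\Id$ and $q_{i}(g)=\ip{Jg\omega_{i}}{g\omega_{i}}$. Then $\Phi_{g}(\omega_{i})\in B(e_{1},r)$ if and only if $\ip{g\omega_{i}}{e_{1}}>0$ and $q_{i}(g)>0$. With $v=g\omega_{i}$ and $w=g\omega_{j}$ we have $\partial_{ab}v=v_{b}e_{a}$ and $\partial_{ab}q_{i}=2v_{b}(Jv)_{a}$. Thus
\begin{align}
\square q_{i} & =2\sum_{a,b}\left(v_{b}(Jv)_{b}+v_{a}J_{ba}v_{b}\right)=2(n+1)q_{i},\label{box}\\
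\Gamma(q_{i},q_{j}) & =4\sum_{a,b}v_{b}(Jv)_{a}w_{a}(Jw)_{b}=4\ip{Jv}{w}^{2}\geq0.\label{gamma}
\end{align}
In particular $\Gamma(q_{i},q_{i})=4q_{i}^{2}$.

Take a smooth nonincreasing function $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $\delta>0$ let $\psi_{i}=\chi(q_{i}/\delta)$ where $\ip{g\omega_{i}}{e_{1}}>0$, and $\psi_{i}=1$ elsewhere. This function is smooth on $G$, because $q_{i}<0$ where $\ip{g\omega_{i}}{e_{1}}=0$. For $f_{\delta}=\psi_{1}\cdots\psi_{m}$ the product rule gives
\[
\square f_{\delta}=\sum_{i}\square\psi_{i}\prod_{l\neq i}\psi_{l}+\sum_{i\neq j}\Gamma(\psi_{i},\psi_{j})\prod_{l\neq i,j}\psi_{l}.
\]
The second sum is nonnegative by (\ref{gamma}) and $\chi^{\prime}\leq0$. By (\ref{box}) and (\ref{gamma}), $\square\psi_{i}$ is either zero or
\[
2(n+1)s\chi^{\prime}(s)+4s^{2}\chi^{\prime\prime}(s),\qquad s=q_{i}/\delta.
\]
Hence $\square f_{\delta}\geq-C\sum_{i}\one_{\{\delta\leq q_{i}\leq2\delta\}}$ with $C$ independent of $\delta$. Averaging with respect to Haar probability measure on $SO(n)$, we get
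\[
\Delta\int_{SO(n)}f_{\delta}(kg)\,dk=\int_{SO(n)}(\square f_{\delta})(kg)\,dk\geq-C\sum_{i}\int_{SO(n)}\one_{\{\delta\leq q_{i}(kg)\leq2\delta\}}\,dk.
\]
As $\delta\rightarrow0$, the right side tends to $0$ boundedly and pointwise. Since $x=k^{-1}e_{1}$ is uniformly distributed, $\int f_{\delta}(kg)\,dk$ tends to $F_{m}(g)$ boundedly and pointwise. Therefore $\Delta F_{m}\geq0$ in the sense of distributions.
\end{proof}

\begin{remark}
Without the shrinking by $r$, the function $\sigma(\Phi_{g}(U))$ is a Poisson integral and is harmonic (see Furstenberg \cite{Fu}). In Proposition \ref{sub} the sign comes from (\ref{gamma}), which is a square although $\Gamma$ is indefinite.
\end{remark}

We next let $g$ degenerate. For $p\in\Sn$ and $t\geq0$, let $g_{t,p}\in G$ multiply $p$ by $e^{-t}$ and fix $p^{\perp}$ pointwise.

\begin{proposition}
\label{limit}If $U$ is open, $U\cap(-U)=\emptyset$ and $p\notin\partial U$, then
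\[
\lim_{t\rightarrow\infty}\sigma\left(U[g_{t,p}]\setminus D_{p}\right)=0.
\]
\end{proposition}

\begin{proof}
The points $\pm p$ cannot both lie in $\overline{U}$. Indeed, if $p\in\overline{U}$ then $p\in U$, and $-U$ is a neighborhood of $-p$ disjoint from $U$.

Let $x\notin\overline{D_{p}}$. Its distance to the equator $p^{\perp}$ is less than $\pi/2-\rho=r$. So $\overline{B}(x,r)$ contains points $y_{\pm}$ with $\pm\ip{y_{\pm}}{p}>0$, and $\Phi_{g_{t,p}}^{-1}(y_{\pm})\rightarrow\pm p$. For all large $t$ one of these two points is outside $U$, which means $x\notin U[g_{t,p}]$. Dominated convergence finishes the proof.
\end{proof}

We can now prove (\ref{iso}). The nonempty compact sets of diameter at most $2\rho$ form a compact family in the Hausdorff metric, and $\sigma$ is upper semicontinuous on it. Let $K$ be a maximizer and $U=\{y:d(y,K)<r\}$. Since $d(K,-K)\geq2r$, we have $U\cap(-U)=\emptyset$, and the same holds for $\Phi_{g}(U)$. If $x,y\in U[g]$, it follows that $d(x,-y)>2r$, that is, $d(x,y)<2\rho$. So $\sigma(U[g])\leq\sigma(K)$. Equality holds at $g=\Id$, because $K\subset U[\Id]$ up to a null set. By Proposition \ref{sub}, $\sigma(U[g])=\sigma(K)$ for all $g$. The set $U[g]$ is disjoint from its antipodal image, so it occupies at most half of $D_{p}$. Now (\ref{iso}) follows from Proposition \ref{limit}.

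\section{Preliminaries for the general case}

Call a set $A\subset\Sn$ \emph{admissible} if it is Borel, $A=-A$, and (\ref{adm}) holds. A measurable set satisfying (\ref{adm}) contains a Borel set $A^{\prime}$ of the same measure, and $A^{\prime}\cup(-A^{\prime})$ is admissible. So we may work with admissible sets.

An \emph{$N$-configuration} consists of open, possibly empty, sets $K_{1},\ldots,K_{N}\subset\Sn$ and signs $\varepsilon_{ij}=\varepsilon_{ji}\in\{\pm1\}$ with $\varepsilon_{ii}=1$, such that
\begin{equation}
\varepsilon_{ij}\ip{x}{y}>\cos2\rho\quad\text{for all }x\in K_{i},\ y\in K_{j}.\label{conf}
\end{equation}
It represents the admissible set $\bigcup_{i}(K_{i}\cup(-K_{i}))$. Let $\mathcal{A}_{N}$ be the class of sets represented in this way. Then $\{\emptyset\}=\mathcal{A}_{0}\subset\mathcal{A}_{1}\subset\cdots$. These classes play the part of the subcritical problems (compare \cite{Mu} for the approximation on $\mathbb{S}^{2}$).

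\begin{proposition}
\label{classes}The following statements hold.

\begin{enumerate}
\item For every admissible $A$ there are sets $E_{k}\in\bigcup_{N}\mathcal{A}_{N}$ with $\sigma(A\triangle E_{k})\rightarrow0$.

\item For fixed $N$ and any sequence $E_{k}\in\mathcal{A}_{N}$, there is $E\in\mathcal{A}_{N}$ with $\sigma(E_{k}\setminus E)\rightarrow0$ along a subsequence.

\item If an $N$-configuration represents a set that is not in $\mathcal{A}_{N-1}$, then the $2N$ sets $\pm K_{i}$ are pairwise disjoint.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Choose a compact set $F=-F\subset A$ with $\sigma(A\setminus F)$ small. For all small $\delta>0$ we have $|\ip{x}{y}|>\cos2\rho+2\delta$ on $F\times F$. Cover $F$ by finitely many caps $K_{i}=B(x_{i},\delta)$ with $x_{i}\in F$, and let $\varepsilon_{ij}$ be the sign of $\ip{x_{i}}{x_{j}}$. This is a configuration. The set it represents lies between $F$ and the $\delta$-neighborhood of $F$, whose measure tends to $\sigma(F)$ as $\delta\rightarrow0$.

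(2) After passing to a subsequence, $E_{k}$ is represented by sets $K_{i,k}$ with signs independent of $k$. Let $C_{i,k}\subset\mathbb{R}^{n}$ be the closed convex cone generated by $K_{i,k}\cup\{0\}$. As $\cos2\rho\geq0$, the inequality
\begin{equation}
\varepsilon_{ij}\ip{x}{y}\geq|x||y|\cos2\rho\label{cone}
\end{equation}
defines a closed convex cone in each variable separately. So it holds on $C_{i,k}\times C_{j,k}$. By the Blaschke selection theorem we may assume that, inside the closed unit ball, $C_{i,k}$ converges to a closed convex cone $C_{i}$. The convergence holds in the Hausdorff metric and hence, by convexity, in measure.

Put $K_{i}=\Sn\cap\operatorname{int}C_{i}$. The boundary of a convex set is null, so $\sigma(K_{i,k}\setminus K_{i})\rightarrow0$. Inequality (\ref{cone}) holds on $K_{i}\times K_{j}$. It is strict there: equality would give $x\neq\pm y$, and a small displacement of $x$ in the open set $K_{i}$ would then violate (\ref{cone}). Thus the $K_{i}$ form a configuration, and we let $E$ be the set it represents.

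(3) No $K_{l}$ is empty, since an empty set could be omitted. Also $K_{i}\cap(-K_{i})=\emptyset$, because $\varepsilon_{ii}=1$. Suppose that $K_{i}$ meets $K_{j}$ or $-K_{j}$ for some $i\neq j$. Replacing $K_{j}$ by $-K_{j}$ and changing the corresponding signs if necessary, we have a point $x\in K_{i}\cap K_{j}$. For every $l$, pick $y\in K_{l}$. Both $\varepsilon_{il}$ and $\varepsilon_{jl}$ equal the sign of $\ip{x}{y}$. So rows $i$ and $j$ of the sign matrix agree, and $K_{i},K_{j}$ can be replaced by the single set $K_{i}\cup K_{j}$. This contradicts the hypothesis.
\end{proof}

Given an $N$-configuration representing $E$, we define
\begin{equation}
U_{i}=\bigcup_{x\in K_{i}}B(x,r),\qquad E^{g}=\bigcup_{i=1}^{N}\left(U_{i}[g]\cup(-U_{i}[g])\right),\quad g\in G.\label{def}
\end{equation}

\begin{proposition}
\label{deform}We have $U_{i}\cap(-U_{i})=\emptyset$ and $E\subset E^{\Id}$. For every $g\in G$, the sets $U_{i}[g]$ form an $N$-configuration with the original signs. In particular $E^{g}\in\mathcal{A}_{N}$.
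\end{proposition}

\begin{proof}
Since $2r=\pi-2\rho$, for $\varepsilon=\pm1$ we have
\begin{equation}
\varepsilon\ip{x}{y}>\cos2\rho\iff d(x,-\varepsilon y)>2r\iff\overline{B}(x,r)\cap\left(-\varepsilon\overline{B}(y,r)\right)=\emptyset.\label{disj}
\end{equation}
So (\ref{conf}) gives $U_{i}\cap(-\varepsilon_{ij}U_{j})=\emptyset$. As $\Phi_{g}$ is an odd bijection, we also have $\Phi_{g}(U_{i})\cap(-\varepsilon_{ij}\Phi_{g}(U_{j}))=\emptyset$. Reading (\ref{disj}) backwards, we obtain (\ref{conf}) for $x\in U_{i}[g]$ and $y\in U_{j}[g]$. Finally, if $x\in K_{i}$ then $\overline{B}(x,r)\subset U_{i}$, because $K_{i}$ is open. Hence $K_{i}\subset U_{i}[\Id]$.
\end{proof}

\section{Proof of the sharp inequality}

We measure how far a set is from fitting into a double cap by
\[
\theta(A)=\min_{p\in\Sn}\sigma(A\setminus D_{p}).
\]
This quantity is rotation invariant, and
\begin{equation}
\theta(A)\leq\theta(A^{\prime})+\sigma(A\setminus A^{\prime}),\qquad\sigma(A)\leq\alpha_{n}(\rho)+\theta(A).\label{theta}
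\end{equation}
The main step is a maximum principle, which we state in a form that will also give stability.

\begin{theorem}
\label{maxp}Let $\eta>0$ and $\lambda\in\mathbb{R}$. If $\sigma(E)\leq\lambda$ for every admissible $E$ with $\theta(E)=\eta$, then $\sigma(A)\leq\lambda$ for every admissible $A$ with $\theta(A)>\eta$.
\end{theorem}

\begin{proof}
Suppose not. By Proposition \ref{classes}(1), some class $\mathcal{A}_{N}$ contains a set with $\theta\geq\eta$ and measure greater than $\lambda$. Take the smallest such $N$, which is at least $1$, and consider
\[
\Lambda_{N}=\sup\left\{\sigma(E):E\in\mathcal{A}_{N},\ \theta(E)\geq\eta\right\}>\lambda.
\]
By Proposition \ref{classes}(2) and (\ref{theta}), the supremum is attained by some $E$. Fix an $N$-configuration representing $E$, define $U_{i}$ and $E^{g}$ by (\ref{def}), and let
\[
Z=\left\{g\in G:\sigma(E^{g})=\Lambda_{N},\ \theta(E^{g})\geq\eta\right\}.
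\]
Proposition \ref{deform} shows that $\Id\in Z$. By Proposition \ref{sub}, $\sigma(E^{g})$ and $\theta(E^{g})$ are continuous functions on $SO(n)\backslash G$. So $Z$ is closed.

We claim that $Z$ is open. Let $g_{0}\in Z$. Since $\Lambda_{N}>\lambda$, the hypothesis forces $\theta(E^{g_{0}})>\eta$. Hence $\theta(E^{g})>\eta$ and $\sigma(E^{g})>\lambda$ for all $g$ near $g_{0}$. For such $g$ we have $\sigma(E^{g})\leq\Lambda_{N}$, because $E^{g}\in\mathcal{A}_{N}$. We also have $E^{g}\notin\mathcal{A}_{N-1}$, by the choice of $N$. Proposition \ref{classes}(3) then gives
\[
\sigma(E^{g})=2\sum_{i=1}^{N}\sigma(U_{i}[g])\quad\text{for }g\text{ near }g_{0}.
\]
This function is subharmonic by Proposition \ref{sub} and has a local maximum at $g_{0}$. So it equals $\Lambda_{N}$ near $g_{0}$, which proves the claim.

As $G$ is connected, $Z=G$. In particular $\theta(E^{g})\geq\eta$ for all $g$. On the other hand, the boundaries of the finitely many open sets $U_{i}$ are nowhere dense, so we can choose $p$ outside all of them. By Proposition \ref{limit},
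\[
\theta(E^{g_{t,p}})\leq2\sum_{i=1}^{N}\sigma\left(U_{i}[g_{t,p}]\setminus D_{p}\right)\rightarrow0\quad\text{as }t\rightarrow\infty.
\]
This is a contradiction.
\end{proof}

By (\ref{theta}), every set with $\theta\leq\eta$ has measure at most $\alpha_{n}(\rho)+\eta$. Theorem \ref{maxp} extends this bound to all admissible sets. Letting $\eta\rightarrow0$ proves Theorem \ref{general}. The case $\rho=\pi/4$ is the inequality in Theorem \ref{main}.

\section{Proof of the stability estimate}

In this section $\rho=\pi/4$ and $n\geq3$. The letters $c,C$ denote positive constants that depend only on $n$. In view of Theorem \ref{maxp}, we only have to study sets close to a double cap. Let $D_{p}(t)$ be the open double cap with poles $\pm p$ and radius $\arctan e^{t}$, so that $D_{p}(0)=D_{p}$.

We begin with sets that are uniformly close to $D_{p}$. Radial slices will be measured by logarithmic length, as in radial symmetrization \cite{Ma}. The use of the Hopf--Lax formula together with a Poincar\'{e} inequality is in the spirit of \cite{BGL}.

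\begin{lemma}
\label{thin}There is $\delta_{0}=\delta_{0}(n)\in(0,1)$ with the following property. If $A$ is admissible and $D_{p}(-\delta_{0})\subset A\subset D_{p}(\delta_{0})$ for some $p$, then $\alpha_{n}-\sigma(A)\geq c\,\theta(A)^{2}$.
\end{lemma}

\begin{proof}
Let $A^{+}=\{x\in A:\ip{x}{p}>0\}$. The direction of $\int_{A^{+}}x\,d\sigma$ is within $C\delta_{0}$ of $p$, and we replace $p$ by this direction. For small $\delta_{0}$ this does not change $A^{+}$, and we now have $D_{p}(-\delta)\subset A\subset D_{p}(\delta)$ with $\delta=C\delta_{0}\leq1/2$.

On the punctured hemisphere about $p$ use the coordinates
\[
x=\frac{p+e^{s}\omega}{\sqrt{1+e^{2s}}},\qquad s\in\mathbb{R},\quad\omega\in\mathbb{S}^{n-2}=\Sn\cap p^{\perp}.
\]
Let $d\omega$ be the uniform probability measure on $\mathbb{S}^{n-2}$. Then $2\,d\sigma=\kappa_{n}w(s)\,ds\,d\omega$, where $\kappa_{n}>0$ and
\[
w(s)=e^{(n-2)s/2}(\cosh s)^{-n/2}=1+\tfrac{n-2}{2}s+O(s^{2}).
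\]
Let $A_{\omega}\subset\mathbb{R}$ be the slice of $A^{+}$ in the direction $\omega$, and let $\varphi(s,\omega)=\one_{A_{\omega}}(s)-\one_{(-\infty,0)}(s)$. This function vanishes for $|s|>\delta$, and $s\varphi\geq0$. Put
\[
h(\omega)=\int\varphi\,ds,\qquad m_{0}=-\int h\,d\omega,\qquad m_{1}=\iint s\varphi\,ds\,d\omega.
\]
Then $|h|\leq\delta$ and $0\leq m_{1}\leq\delta^{2}$. The expansion of $w$ gives
\begin{equation}
\alpha_{n}-\sigma(A)\geq\kappa_{n}\left(m_{0}-\left(\tfrac{n-2}{2}+C\delta\right)m_{1}\right).\label{deficit}
\end{equation}
The integral of $|s|$ over a set of length $\ell$ is at least $\ell^{2}/4$. Also, by our choice of $p$, the integral of $\varphi\,\omega\,w(s)e^{s}(1+e^{2s})^{-1/2}$ vanishes. These two facts give
\begin{equation}
\theta(A)^{2}\leq\sigma(A\triangle D_{p})^{2}\leq Cm_{1},\qquad\left\vert\int h(\omega)\,\omega\,d\omega\right\vert\leq Cm_{1}.\label{center}
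\end{equation}
We will bound $m_{1}$ by $m_{0}$. Expanding $\iint_{s<s^{\prime}}(1-\one_{A_{\omega}}(s))\one_{A_{\omega}}(s^{\prime})\,ds\,ds^{\prime}$ in terms of $\varphi$ yields the identity
\begin{equation}
\int s\varphi\,ds=\frac{h(\omega)^{2}}{2}+\int_{0}^{2\delta}\left\vert(A_{\omega}-\tau)\setminus A_{\omega}\right\vert d\tau,\label{split}
\end{equation}
where $|\cdot|$ is Lebesgue measure. We estimate the two terms on the right, starting with the second.

Let $A_{\omega}^{\ast}=\{s:-s\notin A_{-\omega}\}$. The points with coordinates $(s,\omega)$ and $(s^{\prime},-\omega^{\prime})$ are orthogonal exactly when $e^{s+s^{\prime}}\ip{\omega}{\omega^{\prime}}=1$. Hence
\begin{equation}
A_{\omega}-\tau\subset A_{\omega^{\prime}}^{\ast}\quad\text{whenever }\ip{\omega}{\omega^{\prime}}=e^{-\tau}.\label{incl}
\end{equation}
Note that $\int(\one_{A_{\omega}^{\ast}}-\one_{(-\infty,0)})\,ds=-h(-\omega)$. The case $\tau=0$ of (\ref{incl}) therefore shows that
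\[
\gamma(\omega):=\left\vert A_{\omega}^{\ast}\setminus A_{\omega}\right\vert=-h(\omega)-h(-\omega),\qquad\int\gamma\,d\omega=2m_{0}\geq0.
\]
If $\ip{\omega}{\omega^{\prime}}=e^{-\tau/2}$, then $A_{\omega}-\tau/2\subset A_{\omega^{\prime}}^{\ast}$ and $A_{\omega^{\prime}}-\tau/2\subset A_{\omega}^{\ast}$. Consequently
\[
\left\vert(A_{\omega}-\tau)\setminus A_{\omega}\right\vert\leq\gamma(\omega)+\gamma(\omega^{\prime}).
\]
Such pairs $(\omega,\omega^{\prime})$ exist because $n\geq3$. Averaging over them and using (\ref{split}), we obtain
\begin{equation}
m_{1}\leq\tfrac12\Vert h\Vert_{2}^{2}+8\delta m_{0}.\label{m1}
\end{equation}

We turn to $\Vert h\Vert_{2}$. Comparing lengths in (\ref{incl}) gives $h(\omega)+h(-\omega^{\prime})\leq-\log\cos d(\omega,\omega^{\prime})$ when $d(\omega,\omega^{\prime})<\pi/2$. Since $-\log\cos t\leq t^{2}$ on $[0,1]$ and $2\delta\leq1$,
\[
h(\omega)+h(-\omega^{\prime})\leq d(\omega,\omega^{\prime})^{2}\quad\text{for all }\omega,\omega^{\prime}.
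\]
It follows that the functions
\[
h_{t}(\omega)=\sup_{\omega^{\prime}}\left(h(\omega^{\prime})-d(\omega,\omega^{\prime})^{2}/t\right),\qquad0<t\leq1,
\]
satisfy $0\leq h_{t}-h\leq\gamma\leq2\delta$. In particular $\Vert h_{t}-h\Vert_{2}^{2}\leq4\delta m_{0}$.

The function $h_{t}(\omega)$ is locally Lipschitz in $(t,\omega)$. Replacing $h$ by its upper semicontinuous envelope does not change $h_{t}$, and the supremum is then attained at some $\omega^{\prime}$ with $d(\omega,\omega^{\prime})\leq1$. At a point of differentiability we thus have $\partial_{t}h_{t}=d(\omega,\omega^{\prime})^{2}/t^{2}=|\nabla h_{t}|^{2}/4$. Hence
\[
\int_{0}^{1}\Vert\nabla h_{t}\Vert_{2}^{2}\,dt\leq4\int\gamma\,d\omega=8m_{0},
\]
and we can fix $t$ with $\Vert\nabla h_{t}\Vert_{2}^{2}\leq8m_{0}$.

Let $\Pi$ be the orthogonal projection onto the spherical harmonics of degree at most one on $\mathbb{S}^{n-2}$. The next eigenvalue of the Laplacian is $2(n-1)$, so
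\[
\Vert h-\Pi h\Vert_{2}\leq\Vert h_{t}-\Pi h_{t}\Vert_{2}+\Vert h_{t}-h\Vert_{2}\leq\sqrt{\frac{4m_{0}}{n-1}}+2\sqrt{\delta m_{0}}.
\]
By (\ref{center}), $\Vert\Pi h\Vert_{2}^{2}\leq m_{0}^{2}+Cm_{1}^{2}\leq\delta m_{0}+C\delta^{2}m_{1}$. Inserting both bounds in (\ref{m1}), we find for small $\delta$ that
\[
m_{1}\leq\left(\frac{2}{n-1}+C\sqrt{\delta}\right)m_{0}.
\]
Then (\ref{deficit}) gives $\alpha_{n}-\sigma(A)\geq\kappa_{n}(\frac12-C\sqrt{\delta})m_{1}$. The lemma follows from (\ref{center}) once $\delta_{0}$ is small enough.
\end{proof}

To pass to sets that are close to $D_{p}$ only in measure, we use the spherical Radon transform. For a Borel function $f\geq0$ on $\Sn$, let $Rf(x)$ be its average over the great sphere $\Sn\cap x^{\perp}$. It is known that
\begin{equation}
\Vert Rf\Vert_{L^{n}(\sigma)}\leq C\Vert f\Vert_{L^{n/(n-1)}(\sigma)};\label{radon}
\end{equation}
see \cite[Theorem 2.1]{C} and \cite[Section 3]{Ru}.

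\begin{lemma}
\label{close}There is $\eta_{0}=\eta_{0}(n)\in(0,1)$ such that $\alpha_{n}-\sigma(A)\geq c\,\theta(A)^{2}$ whenever $A$ is admissible and $\sigma(D_{p}\setminus A)\leq\eta_{0}$ for some $p$.
\end{lemma}

\begin{proof}
For $0\leq t\leq\delta_{0}$ consider the nonincreasing functions
\[
a(t)=\sigma\left(A\setminus D_{p}(t)\right),\qquad b(t)=\sigma\left(D_{p}(-t)\setminus A\right).
\]
Observe that the radii of $D_{p}(t)$ and $D_{p}(-t)$ add up to $\pi/2$. Let $t<t^{\prime}\leq\delta_{0}$ and $x\in A\setminus D_{p}(t^{\prime})$. The great sphere $\Sn\cap x^{\perp}$ misses $A$ and meets the closure of $D_{p}(-t^{\prime})$. It therefore contains a cap of radius $c(t^{\prime}-t)$ that lies in $D_{p}(-t)\setminus A$. Thus $R\one_{D_{p}(-t)\setminus A}(x)\geq c(t^{\prime}-t)^{n-2}$, and (\ref{radon}) gives
\begin{equation}
a(t^{\prime})\leq C(t^{\prime}-t)^{-n(n-2)}b(t)^{n-1}\leq C(t^{\prime}-t)^{-n(n-2)}b(t)^{2}.\label{iter}
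\end{equation}

We claim that $2a(t)\leq b(t)$ for some $t\in[0,\delta_{0}]$. Suppose instead that $b<2a$ on the whole interval, and apply De Giorgi's iteration with $t_{k}=(1-2^{-k})\delta_{0}$. By (\ref{iter}) there is $M=M(n)\geq2$ such that
\[
b(t_{k+1})\leq2a(t_{k+1})\leq M^{k+1}b(t_{k})^{2},\qquad k\geq0.
\]
Take $\eta_{0}=M^{-2}$. By induction $b(t_{k})\leq M^{-k-2}$, and so $2a(\delta_{0})\leq M^{-k-3}$ for all $k$. Then $a(\delta_{0})=0$, which contradicts $b(\delta_{0})<2a(\delta_{0})$.

With $t$ as in the claim, let $A^{\prime}=(A\cap D_{p}(t))\cup D_{p}(-t)$. No point of $D_{p}(-t)$ is orthogonal to a point of $D_{p}(t)$, so $A^{\prime}$ is admissible. Moreover $\sigma(A^{\prime})\geq\sigma(A)+a(t)$ and $\theta(A)\leq\theta(A^{\prime})+a(t)$. Lemma \ref{thin} applies to $A^{\prime}$ and gives
\[
\alpha_{n}-\sigma(A)\geq c\,\theta(A^{\prime})^{2}+a(t)\geq c^{\prime}\theta(A)^{2}.\qedhere
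\]
\end{proof}

We now prove Theorem \ref{stab}. Put $\eta=\eta_{0}/2$ and let $A$ be admissible with $\theta(A)\leq\eta$. If $p$ attains $\theta(A)$, then $\sigma(D_{p}\setminus A)=\theta(A)+\alpha_{n}-\sigma(A)$. So either $\alpha_{n}-\sigma(A)\geq\eta$, or Lemma \ref{close} applies. In both cases $\alpha_{n}-\sigma(A)\geq c\,\theta(A)^{2}$. By Theorem \ref{maxp}, every admissible set with $\theta>\eta$ then has measure at most $\alpha_{n}-c\eta^{2}$. Since $\theta\leq1$, we conclude that
\[
\alpha_{n}-\sigma(A)\geq c\eta^{2}\theta(A)^{2}
\]
for all admissible $A$. The reduction at the start of Section 3 decreases neither $\sigma$ nor $\theta$, so the same estimate holds for every measurable set with no two orthogonal points. Finally,
\[
\min_{p}\sigma(A\triangle D_{p})=2\theta(A)+\alpha_{n}-\sigma(A)\leq C\sqrt{\alpha_{n}-\sigma(A)}.
\]
This proves Theorem \ref{stab} and the equality statement in Theorem \ref{main}.

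\begin{remark}
To see that the exponent is optimal, take a nonzero spherical harmonic $Y$ of degree three on $\mathbb{S}^{n-2}$, with Lipschitz constant $L$. Consider the symmetric set with slices $(-\infty,h(\omega))$, where $h=\epsilon Y-L^{2}\epsilon^{2}$. It is admissible, because $h(\omega)+h(-\omega^{\prime})\leq d(\omega,\omega^{\prime})^{2}/2$ and $t^{2}/2\leq-\log\cos t$. Its measure is $\alpha_{n}-O(\epsilon^{2})$. Moving the pole of a double cap changes its slices, to first order, by a linear function of $\omega$. So the distance from this set to the family of double caps is of order $\epsilon$.
\end{remark}

\section{Further remarks}

Two known consequences of the double cap conjecture (see \cite{K1,K2}) now become theorems. We include the short deductions.

\begin{corollary}
A measurable subset of $\mathbb{R}^{n}$ with no two points at distance one has upper density at most $\alpha_{n}$. Hence the measurable chromatic number of $\mathbb{R}^{n}$ is at least $1/\alpha_{n}\sim\sqrt{\pi n/8}\,2^{n/2}$.
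\end{corollary}

\begin{proof}
Let $E$ be such a set, which we may take to be Borel. For each $z\in\mathbb{R}^{n}$, the set $\{x\in\Sn:z+x/\sqrt{2}\in E\}$ has no two orthogonal points, so its measure is at most $\alpha_{n}$. Integrating over $|z|\leq T+1$ gives
\[
\operatorname{vol}\left(E\cap\{|z|\leq T\}\right)\leq\alpha_{n}\operatorname{vol}\{|z|\leq T+1\}.
\]
Now let $T\rightarrow\infty$.
\end{proof}

For comparison, the density bound of Bachoc, Passuello and Thiery \cite{BPT} is $(1.268+o(1))^{-n}$.

\begin{corollary}
If $m\geq n(n+1)/2-1$, there is a compact subset of $\mathbb{R}^{m}$ that cannot be covered by fewer than $1/\alpha_{n}$ sets of smaller diameter. Hence the Borsuk number of $\mathbb{R}^{m}$ is at least $(2^{1/\sqrt{2}}-o(1))^{\sqrt{m}}$.
\end{corollary}

\begin{proof}
Following Kahn and Kalai \cite{KK}, use the map $x\mapsto xx^{T}$. It sends $\Sn$ into the symmetric matrices of trace one, and $|xx^{T}-yy^{T}|^{2}=2-2\ip{x}{y}^{2}$. So the image has diameter $\sqrt{2}$. The closure of any set of smaller diameter has a preimage with no two orthogonal points, and this preimage has measure at most $\alpha_{n}$.
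\end{proof}

Here $2^{1/\sqrt{2}}=1.632\ldots$, while the base obtained in \cite{Ra} is $1.2255\ldots$.

Two related questions are not answered by our argument. The first concerns two sets. Suppose that no point of $A$ is orthogonal to a point of $A^{\prime}$, and take double caps with the same measures as $A$ and $A^{\prime}$. Is the sum of their radii at most $\pi/2$? The deformation applies to such pairs, but the sum of the radii is not a convex function of the two measures, so it need not be subharmonic. The second is Witsenhausen's problem for Hermitian orthogonality on the unit sphere of $\mathbb{C}^{n}$. A complex hyperplane does not disconnect the sphere, and we do not know a substitute for the signs in (\ref{conf}).

\end{document}
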